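\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fc}{\mathfrak{c}}
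\newcommand{\fa}{\mathfrak{a}}

\begin{document}

\title[The hyperbolic circle problem]
{Variance and limiting distribution in the hyperbolic circle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the normalized remainder in the hyperbolic circle problem has a finite variance and a limiting distribution, for every cofinite Fuchsian group, every centre, and every orbit outside a set of Hausdorff dimension zero. For the modular group and the unit groups of Eichler orders, we prove the same for explicit pairs: a CM point, and any algebraic point which is not a CM point for the same field. Both results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The fluctuation of the number of lattice points in a large disc is a classical subject in analytic number theory and spectral geometry. In the Euclidean plane, Cram\'er \cite{Cramer} showed that the normalized remainder has a finite variance, and Heath-Brown \cite{HB} showed that it has a limiting distribution. Let $\HH$ be the hyperbolic plane and $\Gamma\subset\PSL_2(\R)$ a cofinite Fuchsian group. For $z,w\in\HH$, the hyperbolic circle problem concerns
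\[
  N(s)=\#\{\gamma\in\Gamma:\ \dist(z,\gamma w)\le s\}.
\]
Let $\{u_j\}$ be a real orthonormal basis of the discrete spectrum of $\Gamma\backslash\HH$, with Laplace eigenvalues $\lambda_j=1/4+t_j^2$, and let $E_\fa$ be the Eisenstein series of the cusp $\fa$. The Selberg transform of the indicator function of a disc of radius $s$ is
\begin{equation}\label{eqn:hs}
  h_s(t)=2^{3/2}\int_{-s}^{s}(\cosh s-\cosh r)^{1/2}e^{irt}\dd r .
\end{equation}
The main term and the normalized remainder are
\begin{gather*}
  M(s)=\sum_{\lambda_j\le 1/4}h_s(t_j)u_j(z)u_j(w)
  +e^{s/2}\sum_{\fa}E_\fa(z,1/2)E_\fa(w,1/2),\\
  \cE(s)=e^{-s/2}\big(N(s)-M(s)\big).
\end{gather*}
For $\Gamma=\PSL_2(\Z)$ we have $M(s)=6(\cosh s-1)$. Selberg proved $\cE(s)\ll e^{s/6}$ (see \cite[Chapter 12]{Iwaniec}). Phillips and Rudnick \cite{PR} proved that $\cE$ has mean zero, and left open whether its variance is finite.

To describe the expected answer, put for $t>0$
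\[
  m(t)=\sum_{t_j=t}u_j(z)u_j(w),\qquad
  \fc(t)=\frac{\sqrt\pi\,\Gamma(it)}{\Gamma(3/2+it)},
\]
and
\[
  P_Y(s)=2\Re\sum_{0<t\le Y}\fc(t)m(t)e^{its},\qquad
  \sigma^2=2\sum_{t>0}|\fc(t)|^2m(t)^2
  =\sum_{t>0}\frac{2\pi\, m(t)^2}{t(\frac14+t^2)\tanh\pi t}.
\]
The analogue of the Euclidean theorems is the following. (Compare \cite{PR,CR,Cherubini}.)

\begin{conjecture}\label{conj}
We have $\sigma<\infty$ and
\begin{equation}\label{eqn:B2}
  \lim_{Y\to\infty}\limsup_{S\to\infty}\frac1S\int_0^S|\cE(s)-P_Y(s)|^2\dd s=0 .
\end{equation}
Moreover, there is a probability measure $\nu$ on $\R$, with mean $0$ and variance $\sigma^2$, such that
\begin{equation}\label{eqn:dist}
  \lim_{S\to\infty}\frac1S\int_0^S F(\cE(s))\dd s=\int_\R F\dd\nu
\end{equation}
for every continuous $F$ with $F(x)\ll 1+x^2$.
\end{conjecture}

For the mean square, Chamizo \cite{Chamizo2} proved $S^{-1}\int_0^S\cE(s)^2\dd s\ll S^2$, and Cherubini \cite{Cherubini} improved this to $O(S)$.

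For the fractional integral of $\cE$ of any positive order, Cherubini and Risager \cite{CR} obtained a finite variance and a limiting distribution. Averages over the centre were studied by Petridis and Risager \cite{PeR} and by Bir\'o \cite{Biro}.

For the modular group and Heegner points of different discriminants, Chatzakos, Cherubini, Lester and Risager \cite{CCLR} saved a power of $s$ in Selberg's bound. To our knowledge, the mean square of $\cE$ was not known to be bounded for any explicit triple $(\Gamma,z,w)$.

\medskip

Our first result proves the conjecture for all groups and all centres, apart from a very small set of orbits.

\begin{theorem}\label{thm:general}
Let $\Gamma$ be a cofinite Fuchsian group and let $z\in\HH$. Then Conjecture \ref{conj} holds for all $w\in\HH$ outside a set of Hausdorff dimension zero. If $\Gamma$ is cocompact, then $\sigma>0$.
\end{theorem}

The exceptional set in Theorem \ref{thm:general} is not explicit. On arithmetic surfaces we can treat prescribed points. Let $B$ be an indefinite quaternion algebra over $\Q$, possibly $M_2(\Q)$, embedded in $M_2(\R)$ by matrices with algebraic entries. Let $\cO\subset B$ be an Eichler order, let $\cO(n)$ be the set of its elements of determinant $n$, and let $\Gamma=\cO(1)/\{\pm1\}$. This includes $\PSL_2(\Z)$ and the groups $\Gamma_0(q)$.

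A point $x\in\HH$ is a \emph{CM point} if it is fixed by a non-scalar element of some $\cO(n)$, $n\geq 1$. That element generates an imaginary quadratic field $K_x\subset B$. We call $x$ \emph{Diophantine} if there is $A>0$ such that
\begin{equation}\label{eqn:dioph}
  \dist(\gamma x,x)\ge(2n)^{-A}
  \quad\text{for all $n\ge1$ and all $\gamma\in\cO(n)$ with $\gamma x\ne x$.}
\end{equation}
Every algebraic point of $\HH$, and so every CM point, is Diophantine (Lemma \ref{lemma:liouville}).

\begin{theorem}\label{thm:CM}
Let $\Gamma=\cO(1)/\{\pm1\}$, let $z$ be a CM point, and let $w$ be a Diophantine point. If $w$ is a CM point, assume that $K_w\not\cong K_z$. Then Conjecture \ref{conj} holds. If $\Gamma$ is cocompact or $\Gamma=\PSL_2(\Z)$, then $\sigma>0$.
\end{theorem}

A special case can be stated in elementary terms.

\begin{corollary}\label{cor}
Let $D>0$ be a real algebraic number which is not the square of a rational number, and let
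\[
  \Delta_D(X)=\#\{(a,b,c,d)\in\Z^4:\ ad-bc=1,\ D(a^2+c^2)+b^2+d^2\le X\}-\frac{6X}{\sqrt D}.
\]
Then $X^{-1/2}\Delta_D(X)$ has a limiting logarithmic distribution with mean zero, and there is a constant $0<C_D<\infty$ such that
\[
  \int_1^X\Delta_D(x)^2\,\frac{\mathrm{d}x}{x^2}\sim C_D\log X .
\]
\end{corollary}

\begin{remark}
We do not prove Conjecture \ref{conj} for all pairs. In particular the case $z=w$ remains open, and there we cannot even show that $\sigma<\infty$. The available bound $m(t)\ll t/\log t$ allows the partial sums of the series for $\sigma^2$ to grow like $\log\log T$.
\end{remark}

Both proofs start from the observation that the problem lies on the border of convergence. By B\'erard's argument \cite{Berard}, the frequencies $t_j\asymp T$ contribute $O(1/\log T)$ to the mean square of $\cE$. The sum of this bound over dyadic $T$ is the harmonic series, so a further saving of any power of $\log T$ is enough.

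For Theorem \ref{thm:general}, we show that the saving can fail only near $O((\log T)^4)$ points $w$. This uses a large sieve over points, of the kind introduced by Chamizo \cite{Chamizo1}, and the dyadic decomposition of Rademacher and Menshov.

For Theorem \ref{thm:CM}, we give up all cancellation and save a power of $\log T$ in
\begin{equation}\label{eqn:abs}
  \sum_{t_j\le T}|u_j(z)u_j(w)| ,
\end{equation}
where the $u_j$ are Hecke eigenforms. Savings in such sums of absolute values have been obtained from fractional moments of $L$-functions by Lester and Radziwi\l\l\ \cite{LR}, Blomer and Brumley \cite{BB}, and Hua, Huang and Li \cite{HHL}. For two Heegner points on the modular surface, a saving in \eqref{eqn:abs} is due to \cite{CCLR}. Our point $w$ need not be related to any $L$-function, so we work with polynomials in the Hecke operators; see \cite{BBR,SEPS} for related uses of them. The Hecke eigenvalues weighted by $u_j(z)^2$ and by $u_j(w)^2$ follow mixtures of product measures, and these are mutually singular in the manner of Kakutani's theorem \cite{Kakutani}.

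\medskip
\textbf{Structure of this paper.}
In \S\ref{sec:general} we give a criterion for Conjecture \ref{conj} and prove Theorem \ref{thm:general}. In \S\ref{sec:CM} we deduce Theorem \ref{thm:CM} and Corollary \ref{cor} from Proposition \ref{prop:mixed}, which is our form of the bound for \eqref{eqn:abs}. That proposition is proved in \S\ref{sec:mixed}. Implied constants may depend on $\Gamma$ and on the points or compact sets which have been fixed.

\section{Proof of Theorem \ref{thm:general}}\label{sec:general}

Here $\Gamma$ is any cofinite Fuchsian group. For $x,y\in\HH$, define a real measure on $(0,\infty)$ by
\[
  \mu_{x,y}(I)=\sum_{t_j\in I}u_j(x)u_j(y)+\int_I\omega_{x,y}(t)\dd t,
\]
where
\[
  \omega_{x,y}(t)=\frac1{2\pi}\Re\sum_\fa E_\fa(x,\tfrac12+it)\overline{E_\fa(y,\tfrac12+it)} .
\]
A sum over \emph{dyadic} $T$ runs over $T=4,8,16,\dots$. For such $T$ put
\[
  \cV(T;z,w)=\sup\sum_{I}|\mu_{z,w}(I)|^2 .
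\]
The supremum is over all finite families of disjoint intervals $I\subset(T,2T]$ of length at most $1/\log T$. Single points count as intervals. Theorem \ref{thm:general} follows from the next three lemmas.

\begin{lemma}\label{lemma:criterion}
If $\sum_{T\ \mathrm{dyadic}}T^{-3}\cV(T;z,w)<\infty$, then Conjecture \ref{conj} holds for $(z,w)$.
\end{lemma}

\begin{lemma}\label{lemma:few}
Fix $z\in\HH$ and a compact set $\Omega\subset\HH$. For large dyadic $T$, the set
\[
  \Omega_T=\{w\in\Omega:\ \cV(T;z,w)>T^3(\log T)^{-2}\}
\]
can be covered by $O((\log T)^4)$ discs of radius $T^{-1/2}$.
\end{lemma}

\begin{lemma}\label{lemma:positive}
If $\int_1^\infty|\omega_{z,w}(t)|\,t^{-3/2}\dd t<\infty$, then $\sigma\neq0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:general}]
If $w\in\Omega$ lies in only finitely many $\Omega_T$, then Lemma \ref{lemma:criterion} applies, because $\sum_{T\ \mathrm{dyadic}}(\log T)^{-2}$ converges. The other points of $\Omega$ lie in $\bigcup_{T\ge T_0}\Omega_T$ for every $T_0$. For each $\varepsilon>0$ we have
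\[
  \sum_{T\ge T_0\ \mathrm{dyadic}}(\log T)^4\,T^{-\varepsilon/2}\longrightarrow0\qquad(T_0\to\infty).
\]
By Lemma \ref{lemma:few}, these points form a set of Hausdorff dimension zero. Now exhaust $\HH$ by countably many compact sets. If $\Gamma$ is cocompact, then $\omega_{z,w}=0$ and Lemma \ref{lemma:positive} gives $\sigma>0$.
\end{proof}

\subsection{The pre-trace formula and short spectral intervals}

Let $h$ be even, holomorphic in $|\Im t|\le 1/2+\varepsilon$, and $O((1+|t|)^{-2-\varepsilon})$ there. Let $k$ be the radial kernel with Selberg transform $h$. The pre-trace formula \cite[Theorem 7.4]{Iwaniec} reads
\begin{equation}\label{eqn:pretrace}
  \sum_{\gamma\in\Gamma}k(\dist(x,\gamma y))
  =\sum_{\lambda_j\le1/4}h(t_j)u_j(x)u_j(y)+\int_0^\infty h\dd\mu_{x,y}.
\end{equation}
For real $a_i$ and points $x_i$, the measure $\sum_{i,i'}a_ia_{i'}\mu_{x_i,x_{i'}}$ is positive. Hence the Cauchy--Schwarz inequality applies to $\mu_{x,y}(I)$, extended bilinearly in $x$ and $y$. In particular the total variation satisfies
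\begin{equation}\label{eqn:CS}
  |\mu_{x,y}|(I)^2\le\mu_{x,x}(I)\,\mu_{y,y}(I).
\end{equation}

\begin{lemma}\label{lemma:window}
Let $\Omega\subset\HH$ be compact, $T\ge3$ and $1\le R\le\log T$. There is a function $h\ge0$ on $\R$, with $h\ge1$ on $[T-1/R,T+1/R]$, such that for $x,y\in\Omega$,
\[
  \int_0^\infty h\dd\mu_{x,y}\ll T^{1/20}
  +\sum_{\substack{\gamma\in\Gamma\\ \dist(x,\gamma y)\le R/10}}
  \min\Big(\frac TR,\ \frac{T^{1/2}}{\dist(x,\gamma y)^{1/2}}\Big).
\]
\end{lemma}

\begin{proof}
Fix an even Schwartz function $\psi\ge0$, with $\psi\ge1$ on $[-1,1]$, such that $\hat\psi(r)=\int\psi(t)e^{-irt}\dd t$ is supported in $[-1/10,1/10]$. Take $h(t)=\psi(R(t-T))+\psi(R(t+T))$. Then
\[
  k(\rho)=-\frac1{\sqrt2\,\pi}\int_\rho^\infty\frac{g'(r)\dd r}{(\cosh r-\cosh\rho)^{1/2}},
  \qquad g(r)=\frac{\cos(Tr)}{\pi R}\,\hat\psi\Big(\frac rR\Big).
\]
So $k$ is supported in $\rho\le R/10$. We have $g\ll1$, $g'\ll T$ and $\cosh r-\cosh\rho\ge\rho(r-\rho)$. Estimate the range $r\le\rho+1/T$ trivially, and integrate by parts in the rest. This gives $k(\rho)\ll T^{1/2}\rho^{-1/2}$. Since $h\ge0$, we also have
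\[
  |k(\rho)|\le k(0)=\frac1{4\pi}\int_\R h(t)\,t\tanh(\pi t)\dd t\ll \frac TR .
\]
Finally $h(t_j)\ll e^{R/20}\le T^{1/20}$ when $\lambda_j\le1/4$. The lemma follows from \eqref{eqn:pretrace}.
\end{proof}

With $R=1$ the lemma gives $\mu_{x,x}([T-1,T+1])\ll T$. By \eqref{eqn:CS},
\begin{equation}\label{eqn:weyl}
  |\mu_{x,y}|((0,T])\ll T^2\qquad(T\ge1,\ x,y\in\Omega).
\end{equation}
Next fix $x=y$ and take $R=\log T$. The stabilizer of $x$ contributes $O(T/\log T)$. There are $O(T^{1/10})$ other terms, each of size $O(T^{1/2})$. So for fixed $z,w$ we obtain B\'erard's bound
\begin{equation}\label{eqn:berard}
  |\mu_{z,w}|(I)\ll \frac{T}{\log T}
  \quad\text{for intervals $I\subset(T,2T]$ of length at most $1/\log T$.}
\end{equation}

We also need two standard facts about \eqref{eqn:hs}; see \cite[\S2]{Chamizo2} and \cite{CR}. The first is that, for $s\ge1$ and $t>0$,
\[
  h_s(t)=2\sqrt{2\sinh s}\,\Re\Big(\fc(t)e^{its}\,
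  {}_2F_1\Big(-\tfrac12,\tfrac32;1-it;\frac1{1-e^{2s}}\Big)\Big).
\]
The hypergeometric factor is $1+O(e^{-2s})$, its derivative in $t$ is $O(e^{-2s})$, and it is real at $t=0$. The function $\fc(t)-2/(it)$ is smooth at $0$, and $\fc(t),\fc'(t)\ll t^{-3/2}$ for $t\ge1$. Therefore
\begin{equation}\label{eqn:hsasymp}
  e^{-s/2}h_s(t)=2\Re\big(\fc(t)e^{its}\big)+O\big(se^{-2s}(1+t)^{-3/2}\big).
\end{equation}

The second concerns small discs. For $0<\delta<1$, let $\kappa_\delta$ be the indicator function of the disc of radius $\delta$, divided by its area. Its Selberg transform is $\hat\kappa_\delta=h_\delta/h_\delta(i/2)$. For real $t$, \eqref{eqn:hs} gives
\begin{equation}\label{eqn:kappa}
  |\hat\kappa_\delta(t)|\le1,\qquad|\hat\kappa_\delta'(t)|\le\delta,\qquad
  \hat\kappa_\delta(t)\ll(\delta|t|)^{-3/2}.
\end{equation}
Moreover $\hat\kappa_\delta(t)$ is the mean over the disc of the spherical function $\varphi$ with eigenvalue $\lambda=1/4+t^2$. If $\lambda\ge0$, then $|\varphi|\le1$, and the equation $(\varphi'\sinh r)'=-\lambda\varphi\sinh r$ gives $|\varphi'(r)|\le\lambda r/2$. Hence
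\begin{equation}\label{eqn:kappa1}
  |\hat\kappa_\delta(t)-1|\le\lambda\delta^2/4 .
\end{equation}

Let $N_\delta(s)$ be the left side of \eqref{eqn:pretrace} for $(x,y)=(z,w)$ and $h=h_s\hat\kappa_\delta$. Its kernel takes values in $[0,1]$, equals $1$ for $\rho\le s-\delta$, and vanishes for $\rho\ge s+\delta$. Thus
\begin{equation}\label{eqn:sandwich}
  N_\delta(s-\delta)\le N(s)\le N_\delta(s+\delta).
\end{equation}

\subsection{Proof of Lemma \ref{lemma:criterion}}

Write $\mu=\mu_{z,w}$, $\omega=\omega_{z,w}$ and $\cV(T)=\cV(T;z,w)$. Taking single points as intervals, we get $\sum_{T<t\le2T}m(t)^2\le\cV(T)$. So $\sigma<\infty$.

Fix a dyadic $Y$, let $S\to\infty$, and put $\delta=e^{-2S}$. All estimates below are uniform for $S-1\le s\le2S+1$. By \eqref{eqn:kappa1}, the factor $\hat\kappa_\delta$ changes the terms with $\lambda_j\le1/4$ in $N_\delta(s)$ by $O(\delta^2e^s)$. By \eqref{eqn:weyl} and \eqref{eqn:kappa}, the error term in \eqref{eqn:hsasymp} contributes $O(Se^{-2S}\delta^{-1/2})=o(1)$ to $e^{-s/2}N_\delta(s)$. Hence
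\begin{equation}\label{eqn:smoothed}
  \frac{N_\delta(s)-M(s)}{e^{s/2}}
  =\int_0^\infty2\Re\big(\fc(t)e^{its}\big)\hat\kappa_\delta(t)\dd\mu(t)-2\pi\omega(0)+o(1).
\end{equation}

In the range $t\le Y$ we may replace $\hat\kappa_\delta$ by $1$, at a cost $O_Y(S\delta^2)$. The discrete part of $\mu$ then gives $P_Y(s)$. The function $\omega$ is smooth, so by the Riemann--Lebesgue lemma the continuous part gives
\[
  4\omega(0)\int_0^Y\frac{\sin ts}{t}\dd t+o(1)=2\pi\omega(0)+o(1).
\]

The range $t>\delta^{-2}$ contributes $O(\delta^{1/2})$, by \eqref{eqn:weyl} and \eqref{eqn:kappa}.

For the remaining range, let $\varrho$ be the restriction of the measure $\fc\,\hat\kappa_\delta\,\mu$ to $(Y,\delta^{-2}]$, and let $\hat\varrho(s)=\int e^{its}\dd\varrho(t)$. We have shown that \eqref{eqn:smoothed} equals $P_Y(s)+2\Re\hat\varrho(s)+o(1)$. Now $M'(s)\ll e^s$, $\delta e^{s/2}=o(1)$, and $P_Y$, $P_Y'$ are bounded. So \eqref{eqn:sandwich} gives
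\begin{equation}\label{eqn:reduce}
  |\cE(s)-P_Y(s)|\ll|\hat\varrho(s-\delta)|+|\hat\varrho(s+\delta)|+o(1)
  \qquad(S\le s\le2S),
\end{equation}
with an absolute implied constant.

We bound $\hat\varrho$ in mean square by Gallagher's argument \cite{Gallagher}. Put $\tau=1/(4S)$. The Fourier transform of $v\mapsto\varrho((v,v+\tau])$ has modulus $|\hat\varrho(s)|\,|2\sin(\tau s/2)/s|$, and the last factor is $\gg\tau$ for $|s|\le4S$. By Plancherel's theorem,
\[
  \frac1S\int_{-4S}^{4S}|\hat\varrho(s)|^2\dd s
  \ll\frac1\tau\int_\R|\varrho((v,v+\tau])|^2\dd v
  \le\sup_{v}\sum_{n\in\Z}\big|\varrho\big((v+n\tau,v+(n+1)\tau]\big)\big|^2 .
\]
Each of these intervals meets at most two of the ranges $(T,2T]$ with $Y\le T\le\delta^{-2}$, and for these $T$ we have $\tau\le1/\log T$. If $I\subset(T,2T]$ is an interval of length at most $\tau$, partial summation and \eqref{eqn:kappa} give
\[
  |\varrho(I)|\ll T^{-3/2}\sup_{J\subset I}|\mu(J)|,
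\]
where $J$ runs over intervals. Together with \eqref{eqn:reduce}, this shows that
\[
  \limsup_{S\to\infty}\frac1S\int_S^{2S}|\cE(s)-P_Y(s)|^2\dd s
  \ll\sum_{T\ge Y\ \mathrm{dyadic}}T^{-3}\cV(T),
\]
with a constant independent of $Y$. Splitting $[0,S]$ into dyadic intervals and letting $Y\to\infty$, we obtain \eqref{eqn:B2}.

It remains to construct $\nu$. Consider a product of unit circles indexed by the distinct positive numbers $t$ among the $t_j$. Let $G$ be the closure in it of $\{(e^{its})_t:s\in\R\}$, with its Haar probability measure. The coordinates $\zeta_t$ and their conjugates are distinct non-trivial characters of $G$. So the sums
\[
  Z_Y=2\Re\sum_{0<t\le Y}\fc(t)m(t)\zeta_t
\]
converge in $L^2(G)$ to a function $Z$ with mean $0$ and variance $\sigma^2$. Let $\nu$ be the law of $Z$. By the Kronecker--Weyl theorem, $S^{-1}\int_0^SF(P_Y(s))\dd s\to\int_GF(Z_Y)$ for continuous $F$. With \eqref{eqn:B2}, this proves \eqref{eqn:dist} for Lipschitz $F$ and for $F(x)=x^2$. Weak convergence and convergence of the second moments together imply \eqref{eqn:dist} for all continuous $F\ll1+x^2$. \qed

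\subsection{Proof of Lemma \ref{lemma:few}}

Let $w_1,\dots,w_n\in\Omega_T$ satisfy
\begin{equation}\label{eqn:separated}
  \dist(w_i,\gamma w_{i'})\ge T^{-1/2}\qquad(i\ne i',\ \gamma\in\Gamma),
\end{equation}
and suppose that $n\le T^{1/4}$. We will show that $n\ll(\log T)^4$. For large $T$, the same bound then holds for a maximal family satisfying \eqref{eqn:separated}. The discs of radius $T^{-1/2}$ about the $\Gamma$-translates of a maximal family cover $\Omega_T$. For each $i$ only $O(1)$ of them meet $\Omega$, so the lemma follows.

We first prove a large sieve inequality. Let $J$ be an interval contained in $(U,U+1]$, where $T\le U<2T$. Let $h$ be given by Lemma \ref{lemma:window}, with $U$ in place of $T$ and $R=1$. Then $\int h\dd\mu_{w_i,w_{i'}}$ is $O(T)$ for $i=i'$, and is $O(T^{3/4})$ otherwise, by \eqref{eqn:separated}. For real $a_i$, the Cauchy--Schwarz inequality and positivity give
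\begin{align*}
  \Big|\sum_ia_i\mu_{z,w_i}(J)\Big|^2
  &\le\mu_{z,z}(J)\sum_{i,i'}a_ia_{i'}\int_0^\infty h\dd\mu_{w_i,w_{i'}}\\
  &\ll\mu_{z,z}(J)\,(T+nT^{3/4})\sum_ia_i^2 .
\end{align*}
Choosing $a_i=\mu_{z,w_i}(J)$, we get
\begin{equation}\label{eqn:sieve}
  \sum_{i\le n}|\mu_{z,w_i}(J)|^2\ll T\mu_{z,z}(J).
\end{equation}

Next we remove the supremum in $\cV$. Mark the integers in $(T,2T]$. Mark also, for each positive integer $l$, the least $v\le2T$ with $\mu_{z,z}((T,v])\ge l$, if there is one. The marked points and the open intervals between them partition $(T,2T]$ into \emph{cells}. By \eqref{eqn:weyl} there are $O(T^2)$ cells, and every cell which is not a point has $\mu_{z,z}$-measure at most $1$.

For each integer $U$, number the cells in $(U,U+1]$ from left to right. A \emph{block} is the union of those cells whose numbers lie in a range $(a2^b,(a+1)2^b]$ with integers $a,b\geq0$. Let $\mathcal J$ be the set of all blocks. It does not depend on $w$. Each point lies in $O(\log T)$ blocks, and each run of consecutive cells in $(U,U+1]$ is a disjoint union of $O(\log T)$ blocks.

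An interval in the definition of $\cV$ is a disjoint union of at most two such runs and at most two intervals $I'$ contained in open cells. For the latter, \eqref{eqn:CS} gives $|\mu_{z,w}(I')|^2\le\mu_{w,w}(I')$. By \eqref{eqn:weyl}, they contribute $O(T^2)$ in total. Applying the Cauchy--Schwarz inequality to the runs, we obtain
\[
  \cV(T;z,w)\ll T^2+\log T\sum_{J\in\mathcal J}|\mu_{z,w}(J)|^2\qquad(w\in\Omega).
\]
We sum this over the $w_i$, and use \eqref{eqn:sieve} and \eqref{eqn:weyl}. The result is
\[
  \frac{nT^3}{(\log T)^2}\ll nT^2+T\log T\sum_{J\in\mathcal J}\mu_{z,z}(J)
  \ll nT^2+T^3(\log T)^2 .
\]
Thus $n\ll(\log T)^4$. \qed

\subsection{Proof of Lemma \ref{lemma:positive}}

Suppose that $m(t)=0$ for all $t>0$. Then
\[
  N_\delta(s)=\sum_{\lambda_j\le1/4}h_s(t_j)\hat\kappa_\delta(t_j)u_j(z)u_j(w)
  +\int_0^\infty h_s(t)\hat\kappa_\delta(t)\omega_{z,w}(t)\dd t .
\]
We have $h_s(t)\ll(1+t)^{-3/2}$, locally uniformly in $s\ge1$. By dominated convergence, $N_\delta$ tends to a continuous function on $[1,\infty)$ as $\delta\to0$. But $N_\delta(s)\to N(s)$ at every point of continuity of $N$, and $N$ is an unbounded step function. This is a contradiction. \qed

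\section{Proof of Theorem \ref{thm:CM}}\label{sec:CM}

From now on $\Gamma=\cO(1)/\{\pm1\}$. The arithmetic input is the following improvement of \eqref{eqn:weyl}. Its proof is postponed to \S\ref{sec:mixed}.

\begin{proposition}\label{prop:mixed}
Let $z,w$ be as in Theorem \ref{thm:CM}. There is $\eta>0$, depending on $\Gamma,z,w$, such that
\[
  |\mu_{z,w}|((0,T])\ll T^2(\log T)^{-\eta}\qquad(T\ge2).
\]
\end{proposition}

By this proposition and \eqref{eqn:berard},
\[
  \cV(T;z,w)\ll\frac T{\log T}\,|\mu_{z,w}|((T,2T])\ll\frac{T^3}{(\log T)^{1+\eta}} .
\]
So Lemma \ref{lemma:criterion} applies, and Conjecture \ref{conj} holds for $(z,w)$.

To show that $\sigma>0$, we check the hypothesis of Lemma \ref{lemma:positive}. It is trivial for cocompact $\Gamma$, so let $\Gamma=\PSL_2(\Z)$. Young \cite[Theorem 1.1]{Young} proved that
\[
  E(w,\tfrac12+it)\ll(1+|t|)^{3/8+\varepsilon}
\]
for $w$ in a fixed compact set. Since $z$ is a CM point, $\zeta(2s)E(z,s)$ is, up to an elementary factor, the Epstein zeta function of a positive integral binary quadratic form. This is a Dirichlet series of degree two with coefficients $O(n^\varepsilon)$. The approximate functional equation, the mean value theorem for Dirichlet polynomials and the bound $1/\zeta(1+2it)\ll t^\varepsilon$ give the classical estimate
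\[
  \int_T^{2T}|E(z,\tfrac12+it)|^2\dd t\ll T^{1+\varepsilon}.
\]
Hence $\int_T^{2T}|\omega_{z,w}(t)|\,t^{-3/2}\dd t\ll T^{-1/8+\varepsilon}$, which is summable over dyadic $T$. This proves Theorem \ref{thm:CM}.

\medskip

We now check that the theorem covers algebraic points.

\begin{lemma}\label{lemma:liouville}
Every algebraic point $x\in\HH$ is Diophantine.
\end{lemma}

\begin{proof}
For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\cO(n)$ we have
\[
  \sinh\frac{\dist(\gamma x,x)}2=\frac{|cx^2+(d-a)x-b|}{2\sqrt n\,\Im x}.
\]
We may assume that $\dist(\gamma x,x)\le1$. Then $n^{-1/2}\gamma$ lies in a fixed compact set, so the coordinates of $\gamma$ in a $\Z$-basis of $\cO$ are $O(\sqrt n)$. The number $cx^2+(d-a)x-b$ is a linear form in these coordinates with fixed algebraic coefficients. By Liouville's inequality it is either zero or $\gg n^{-C}$, for some $C$ independent of $\gamma$ and $n$.
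\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $\Gamma=\PSL_2(\Z)$, $z=i$ and $w=i\sqrt D$. The point $w$ is algebraic and does not lie in $\Q(i)$, so Theorem \ref{thm:CM} applies. We have
\[
  2\sqrt D\cosh\dist(i,\gamma w)=D(a^2+c^2)+b^2+d^2 .
\]
With $X=2\sqrt D\cosh s$, it follows that $\Delta_D(X)=2e^{s/2}\cE(s)-12$. So
\[
  X^{-1/2}\Delta_D(X)=(2D^{-1/4}+o(1))\,\cE(s)+o(1),
\]
and $\mathrm{d}X/X=\tanh s\dd s$. The corollary follows from \eqref{eqn:dist}, with $C_D=4\sigma^2/\sqrt D$.
\end{proof}

\section{Upper bounds for mixed moments of eigenfunctions}\label{sec:mixed}

This section contains the proof of Proposition \ref{prop:mixed}. The letter $x$ stands for either $z$ or $w$. By Lemma \ref{lemma:liouville} and our hypothesis, both points satisfy \eqref{eqn:dioph} with a common $A$. We assume that $T$ is large.

\subsection{Hecke operators acting on a small disc}

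Let $q$ be the reduced discriminant of $\cO$. For $(n,q)=1$, the Hecke operator is
\[
  \cT_nf(y)=\frac1{\sqrt n}\sum_{\gamma\in\cO(1)\backslash\cO(n)}f(\gamma y).
\]
These operators are bounded and self-adjoint on $L^2(\Gamma\backslash\HH)$. They commute with each other and with the spectral projections of the Laplacian. The Hecke relations say that
\begin{equation}\label{eqn:hecke}
  \cT_n=\prod_{p^j\|n}U_j(\cT_p/2),\qquad\text{where}\quad U_j(\cos\theta)=\frac{\sin(j+1)\theta}{\sin\theta}.
\end{equation}
Put
\[
  F_x(y)=\sum_{\gamma\in\Gamma}\kappa_{1/T}(\dist(y,\gamma x)),\qquad
  r_x(n)=\frac{\#\{\gamma\in\cO(n):\gamma x=x\}}{\#\{\gamma\in\cO(1):\gamma x=x\}} .
\]
As in the amplification method of Iwaniec and Sarnak \cite{IS}, we must count the elements of $\cO(n)$ which nearly fix $x$. In our range they fix it exactly.

\begin{lemma}\label{lemma:returns}
We have $\|F_x\|^2\ll T^2$. If $(n,q)=1$ and $(2n)^A<T/2$, then
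\[
  \langle\cT_nF_x,F_x\rangle=\frac{r_x(n)}{\sqrt n}\,\|F_x\|^2 .
\]
\end{lemma}

\begin{proof}
Unfolding, with $\mathrm{d}y$ the hyperbolic area, we get
\[
  \langle\cT_nF_x,F_x\rangle=\frac1{\sqrt n}\sum_{\gamma\in\cO(n)/\{\pm1\}}
  \int_\HH\kappa_{1/T}(\dist(y,x))\,\kappa_{1/T}(\dist(y,\gamma^{-1}x))\dd y .
\]
If $\gamma x\ne x$, then the two discs are disjoint by \eqref{eqn:dioph}. If $\gamma x=x$, then the integral is the reciprocal of the area of the disc, which is $O(T^2)$. Comparing with the case $n=1$ gives both claims.
\end{proof}

\subsection{A random model for the Hecke eigenvalues}

Suppose that $x$ is a CM point. The elements of $\cO(n)$ fixing $x$ are the elements of norm $n$ in the quadratic order $\cO_x=\cO\cap K_x$. So $r_x(n)$ is the number of principal ideals of norm $n$ in $\cO_x$.

Let $q'$ be the product of $q$ and the discriminants of the one or two orders $\cO_x$. Let $L$ be the compositum of their ring class fields. It is Galois over $\Q$ and unramified outside $q'$. Let $\mathcal C$ be the set of conjugacy classes of $\operatorname{Gal}(L/\Q)$.

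For a CM point $x$, let $\Xi_x$ be the character group of $\operatorname{Pic}(\cO_x)$. For $\chi\in\Xi_x$ and $p\nmid q'$, set
\[
  (\alpha_p,\beta_p)=
  \begin{cases}
    (\chi(\mathfrak p),\overline{\chi(\mathfrak p)}),&\text{if $p\cO_x=\mathfrak p\bar{\mathfrak p}$,}\\
    (1,-1),&\text{if $p$ is inert in $K_x$.}
  \end{cases}
\]
By class field theory, these are the eigenvalues of Frobenius in the two-dimensional representation of $\operatorname{Gal}(L/\Q)$ induced by $\chi$. Its determinant is the quadratic character of $K_x$. We denote its trace by $a_\chi\in\R^{\mathcal C}$.

If $w$ is not a CM point, then $r_w$ is the indicator function of the squares. In this case we let $\Xi_w$ consist of a single symbol $\chi$, with $(\alpha_p,\beta_p)=(1,-1)$ for all $p$, and $a_\chi=0$.

In both cases $\alpha_p+\beta_p=a_\chi(\mathrm{Frob}_p)$. By orthogonality of characters, for $(n,q')=1$,
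\begin{equation}\label{eqn:rx}
  r_x(n)=\frac1{|\Xi_x|}\sum_{\chi\in\Xi_x}\prod_{p^j\|n}s_j(\alpha_p,\beta_p),
  \qquad s_j(\alpha,\beta)=\sum_{i=0}^j\alpha^i\beta^{j-i}.
\end{equation}
The hypothesis on the fields enters only through the fact that
\begin{equation}\label{eqn:distinct}
  a_\chi\ne a_{\chi'}\qquad(\chi\in\Xi_z,\ \chi'\in\Xi_w).
\end{equation}
If $w$ is not a CM point, this holds because $a_\chi(1)=2$. If $w$ is a CM point, the two representations have different determinants, so they are not isomorphic and their traces differ.

Given $\chi\in\Xi_x$, let $X_p=2\cos\theta_p$, for $p\nmid q'$, be independent random variables, where $\theta_p\in[0,\pi]$ has the density
\[
  \frac2\pi\sin^2\theta\sum_{j\ge0}\frac{s_j(\alpha_p,\beta_p)}{p^{j/2}}U_j(\cos\theta)
  =\frac2\pi\cdot\frac{(1-\alpha_p\beta_p/p)\sin^2\theta}
  {\big|(1-\alpha_pe^{i\theta}p^{-1/2})(1-\beta_pe^{i\theta}p^{-1/2})\big|^2}.
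\]
The equality is Cauchy's identity, together with the stability of $\{\alpha_p,\beta_p\}$ under complex conjugation. It shows that the density is nonnegative. The $U_j(\cos\theta)$ are orthonormal for $\frac2\pi\sin^2\theta\dd\theta$. Hence the total mass is $1$, and the expectation $\mathbb E_\chi$ satisfies
\begin{equation}\label{eqn:EU}
  \mathbb E_\chi\, U_j(X_p/2)=s_j(\alpha_p,\beta_p)\,p^{-j/2}.
\end{equation}

\begin{lemma}\label{lemma:model}
Let $Q$ be a polynomial of total degree at most $\ell$, in variables indexed by the primes $p\le P$ with $p\nmid q'$. If $(2P^\ell)^A<T/2$, then
\[
  \big\langle Q\big((\cT_p)_p\big)F_x,F_x\big\rangle
  =\frac{\|F_x\|^2}{|\Xi_x|}\sum_{\chi\in\Xi_x}\mathbb E_\chi\,Q\big((X_p)_p\big).
\]
\end{lemma}

\begin{proof}
By linearity we may take $Q=\prod_pU_{j_p}(X_p/2)$ with $\sum j_p\le\ell$. By \eqref{eqn:hecke}, the operator is then $\cT_n$ with $n=\prod p^{j_p}\le P^\ell$. Now use Lemma \ref{lemma:returns}, \eqref{eqn:rx} and \eqref{eqn:EU}.
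\end{proof}

\subsection{Bounds for moments of sums over primes}

Put
\[
  P=\exp\big(\sqrt{\log T}\big),\qquad V=\log\log P=\tfrac12\log\log T .
\]
For $C\in\mathcal C$, let $\mathcal P_C$ be the set of primes $p\le P$, $p\nmid q'$, with Frobenius class $C$. The field $L$ is fixed, so the Chebotarev density theorem gives $V_C:=\sum_{p\in\mathcal P_C}1/p\asymp V$. Define the vector $W=(W_C)_{C\in\mathcal C}$ and the polynomials $Q_x$ by
\[
  W_C=\frac1{V_C}\sum_{p\in\mathcal P_C}\frac{X_p}{\sqrt p},\qquad
  Q_x(v)=\prod_{\chi\in\Xi_x}|v-a_\chi|^2\quad(v\in\R^{\mathcal C}),
\]
where $|\cdot|$ is the Euclidean norm. The polynomials $Q_z$ and $Q_w$ do not depend on $T$. They are nonnegative and tend to infinity with $|v|$. By \eqref{eqn:distinct} they have no common real zero. So there is a constant $b>0$ such that
\begin{equation}\label{eqn:separate}
  \max\big(Q_z(v),Q_w(v)\big)\ge b\qquad(v\in\R^{\mathcal C}).
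\end{equation}
Let $\mathbf Q_x$ be the operator obtained from $Q_x(W)$ by substituting $\cT_p$ for $X_p$.

\begin{lemma}\label{lemma:moments}
There is a constant $C_0$ such that, for all integers $1\le k\le V$,
\[
  \langle\mathbf Q_x^kF_x,F_x\rangle\le\Big(\frac{C_0k}V\Big)^k\|F_x\|^2 .
\]
\end{lemma}

\begin{proof}
Write $e=|\Xi_x|$. The polynomial $Q_x(W)^k$ has degree $2ek\ll\log\log T$, and $P^{2ek}=T^{o(1)}$. By Lemma \ref{lemma:model}, it suffices to bound $\mathbb E_\chi Q_x(W)^k$ for each $\chi\in\Xi_x$.

By \eqref{eqn:EU} with $j=1$, we have $\mathbb E_\chi W=a_\chi$. The $X_p$ are independent and lie in $[-2,2]$, and $\sum_{p\in\mathcal P_C}1/(pV_C^2)=1/V_C$. By Hoeffding's inequality, the probability that $|W_C-a_\chi(C)|\ge u$ is at most $2\exp(-u^2V_C/8)$. Integrating, we find a constant $C_1$ with
\[
  \mathbb E_\chi|W-a_\chi|^{2l}\le(C_1l/V)^l\qquad(l\ge1).
\]
Also $Q_x(v)\le C_2\big(|v-a_\chi|^2+|v-a_\chi|^{2e}\big)$ for a constant $C_2$. Therefore
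\[
  \mathbb E_\chi Q_x(W)^k\le(2C_2)^k\Big((C_1k/V)^k+(C_1ek/V)^{ek}\Big).
\]
Since $(k/V)^{ek}\le(k/V)^k$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mixed}}

Let $\Pi$ be the spectral projection of $\mathbf Q_z$ on $[b,\infty)$. We apply the spectral theorem to the commuting operators $\cT_p$, $p\le P$, $p\nmid q'$. By \eqref{eqn:separate}, for every $k\ge1$,
\[
  \Pi\le b^{-k}\mathbf Q_z^k,\qquad1-\Pi\le b^{-k}\mathbf Q_w^k .
\]
Take $k=\lfloor\eta_0V\rfloor$ with $\eta_0=\min(1,b/(4C_0))$. Then Lemma \ref{lemma:moments} gives
\begin{equation}\label{eqn:singular}
  \|\Pi F_z\|\le2^{-k}\|F_z\|,\qquad\|(1-\Pi)F_w\|\le2^{-k}\|F_w\| .
\end{equation}

Choose a Borel function $g:(0,T]\to\{\pm1\}$ with $g\,\mu_{z,w}=|\mu_{z,w}|$ on $(0,T]$. Let $\mathbf G$ be the function of the Laplacian which multiplies by $g(t)$ at the point $1/4+t^2$ of the spectrum for $0<t\le T$, and by $0$ elsewhere. It has norm at most $1$, and it commutes with $\Pi$.

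If $u$ is an automorphic eigenfunction with parameter $t$, then the integral of $F_xu$ over $\Gamma\backslash\HH$ is $\hat\kappa_{1/T}(t)u(x)$. By \eqref{eqn:kappa1}, we have $\hat\kappa_{1/T}(t)\ge1/2$ for $0<t\le T$. So Parseval's identity gives
\[
  \langle\mathbf GF_z,F_w\rangle=\int_{(0,T]}\hat\kappa_{1/T}(t)^2\dd|\mu_{z,w}|(t)
  \ge\tfrac14\,|\mu_{z,w}|((0,T]).
\]
On the other hand, by \eqref{eqn:singular} and Lemma \ref{lemma:returns},
\[
  \langle\mathbf GF_z,F_w\rangle
  =\langle\mathbf G\Pi F_z,F_w\rangle+\langle\mathbf GF_z,(1-\Pi)F_w\rangle
  \ll2^{-k}T^2 .
\]
Since $2^{-k}\ll(\log T)^{-\eta}$ with $\eta=\frac12\eta_0\log2$, the proposition is proved. \qed

\end{document}
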